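\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}
\renewcommand{\theTheorem}{\Alph{Theorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\CH}{\widehat{CH}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Filtered $n$-color homology and five-cycle double covers]{Nonvanishing of filtered $n$-color homology and the five-cycle double cover conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we show that the filtered $n$-color homology of Baldridge and McCarty is nonzero for every bridgeless trivalent graph exactly when $n\geq 5$. This was previously known for $n\geq 8$. We obtain the result by proving the strong five-cycle double cover conjecture: given a circuit in a bridgeless trivalent graph, there are five even subgraphs that cover every edge exactly twice, one of which contains the circuit. The five-cycle double cover conjecture of Celmins and Preissmann and the strong cycle double cover conjecture follow for all bridgeless graphs. The proof is an induction on graphs with boundary and does not use a computer.
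\end{abstract}

\maketitle

\section{Introduction}

Baldridge and McCarty \cite{BM} use a topological quantum field theory to associate to each ribbon graph $\Gamma$ and each $n>1$ the \emph{filtered $n$-color homology} $\CH^*_n(\Gamma;\BC)$. Their Theorem~D identifies its total dimension $T(\Gamma,n)$ with the number of ways to insert half-twists into the bands of $\Gamma$ and then properly color the faces of the resulting surface with $n$ colors. When the underlying graph $G$ is trivalent, this number depends only on $G$ and is written $T(G,n)$.

The basic question about this homology is when it is nonzero. For trivalent graphs, Theorem~F of \cite{BM} reduces the question to edge coloring when $n=3$, and to face coloring when $\Gamma$ is a plane graph and $n$ is a power of two. Nonvanishing for some $n$, on every bridgeless trivalent graph, is equivalent to the cycle double cover conjecture \cite[Section 7.1]{BM}. That conjecture was proved by OpenAI in July 2026 \cite{OpenAI} (see also \cite{Oum}), and the proof gives nonvanishing for $n\geq 8$. We find the exact threshold. In particular, we
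\begin{enumerate}
\item prove nonvanishing for all $n\geq5$, with no planarity hypothesis, and show that this range is best possible,
\item prove the five-cycle double cover conjecture, in the strong form in which one circuit is prescribed, and
\item prove an extension theorem for trivalent graphs with boundary, from which the other two results follow.
\end{enumerate}
These are Theorems A--C of the next three subsections.

\subsection{Nonvanishing of the filtered $n$-color homology}
The first theorem also allows one vertex of arbitrary valence, with an arbitrary cyclic order of its edges.

\begin{Theorem}\label{thm:A}
Let $\Gamma$ be a ribbon graph, orientable or not, of a connected graph $G$ that has at most one vertex of valence greater than three. For every $n\geq5$,
$$\CH^*_n(\Gamma;\BC)\neq 0 \quad\text{if and only if}\quad G \text{ is bridgeless.}$$
Furthermore, both bounds are sharp:
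\begin{enumerate}
\item the homology of the Petersen graph vanishes for $n\leq4$, and
\item there is a bridgeless ribbon graph with two vertices, both of valence five, whose homology vanishes for every $n$.
\end{enumerate}
\end{Theorem}

It is conjectured in \cite[Section 7.1]{BM} that every bridgeless ribbon graph has nonzero homology for some $n$. Theorem~\ref{thm:A} proves this, with $n=5$, when at most one vertex has valence greater than three, and Statement (2) shows that it fails in general.

\subsection{Five even subgraphs and a prescribed circuit}
A \emph{circuit} is a connected $2$-regular subgraph, and a subgraph is \emph{even} if all its valences are even. A \emph{$k$-cycle double cover} is a list of $k$ even subgraphs, possibly empty, such that every edge lies in exactly two of them. Celmins \cite{Celmins} and Preissmann \cite{Preissmann} conjectured that every bridgeless graph has a $5$-cycle double cover. The strong cycle double cover conjecture, attributed to Seymour (see \cite{HZZ,Zhang}), asks for a double cover by circuits that includes any given circuit. Hoffmann-Ostenhof \cite{HO} combined the two into the \emph{strong $5$-cycle double cover conjecture}, which is our second theorem.

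\begin{Theorem}\label{thm:B}
Let $G$ be a bridgeless trivalent graph and let $P$ be a circuit of $G$. Then $G$ has a $5$-cycle double cover in which $P$ is a component of one of the five even subgraphs.
\end{Theorem}

Standard arguments remove the condition on valences.

\begin{corollary}\label{cor:general}
Let $G$ be any bridgeless graph and let $P$ be a circuit of $G$.
\begin{enumerate}
\item $G$ has a $5$-cycle double cover, one member of which contains $P$.
\item $P$ belongs to a list of circuits that covers every edge of $G$ exactly twice.
\item The edges of $G$ can be covered by four even subgraphs of total size at most $\frac85|E(G)|$.
\end{enumerate}
\end{corollary}

Statement (3) improves the bound $\frac53|E(G)|$ of \cite{AT,BJJ} for general bridgeless graphs.

\subsection{Configurations and their models}
The existence of a cover is too weak a statement to carry an induction. We work instead with \emph{configurations}, the connected pieces obtained by cutting edges of a bridgeless trivalent graph. The cut edges are called terminals. A $5$-cycle double cover labels each edge with two of five colors, and we take the colors to be $\BF_4\cup\{\infty\}$. Each nonzero $x\in\BF_4$ is the sum of exactly two pairs of distinct elements of $\BF_4$. An assignment of nonzero values to the terminals is \emph{good} if every choice of such pairs that satisfies one necessary parity condition extends over the configuration. A \emph{model} of a configuration is a graph with the same terminals, all of whose nowhere zero $\BF_4$-flows have good boundary values. It is \emph{colorable} if it has at least one such flow. Precise definitions are in Section~\ref{sec:prelim}.

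\begin{Theorem}\label{thm:C}
Every configuration has a colorable model.
\end{Theorem}

Thus every configuration has as much freedom on its boundary as a $3$-edge colorable one, including the freedom to switch Kempe chains. The proof removes small cuts and nearby pairs of terminals, and then finds a circuit that passes close to two terminals and does not separate the terminals that lie off it. That circuit receives the color $\infty$ and becomes a single vertex of the model.

\subsection{Background to the methods in this paper}
The main algebraic input is a parity lemma from Ulyanov's proof of Sabidussi's compatibility conjecture \cite{Ulyanov}. Lemma~\ref{lem:parity} is his Lemma~5.1, and Lemma~\ref{lem:walk} is his computation, applied to arbitrary zero-sum boundary values. He deduced Theorem~\ref{thm:B} in the case where $P$ is a dominating circuit. Earlier, Hoffmann-Ostenhof, Zhang and Zhang \cite[Theorem 3.1]{HZZ} obtained a $5$-cycle double cover from a nonseparating even subgraph whose contraction has a nowhere zero $4$-flow, and proposed finding such a subgraph as a route to the conjecture. Good assignments are a boundary version of their argument. Hu\v{s}ek and \v{S}\'amal \cite{HS} give a different flow criterion, based on \cite{OpenAI}.

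Absorbing short paths and circuits one at a time follows the plan of Seymour's $6$-flow theorem \cite{Seymour}. Lemma~\ref{lem:catlin} is a form of Catlin's reduction of $4$-circuits \cite{Catlin}, the use of Kempe chains at a $4$-edge cut goes back to Birkhoff \cite{Birkhoff}, and the second half of the proof of Lemma~\ref{lem:circuit} is an extremal argument in the style of Tutte \cite{Tutte}. The new ingredients are the inductive statement, Theorem~\ref{thm:C}, and the circuit found in Lemma~\ref{lem:circuit}. We use neither the theorem of \cite{OpenAI} nor the four color theorem.

\subsection{Outline of this paper}
Section~\ref{sec:prelim} sets up the definitions. Section~\ref{sec:A} deduces Theorem~\ref{thm:A} and Corollary~\ref{cor:general} from Theorem~\ref{thm:B}. Section~\ref{sec:B} shows how to color around a circuit and deduces Theorem~\ref{thm:B} from Theorem~\ref{thm:C}, which is proved in Section~\ref{sec:C}. Readers interested only in cycle double covers need no homology and can go from Section~\ref{sec:prelim} directly to Section~\ref{sec:B}.

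\section{Preliminaries}\label{sec:prelim}

\subsection{Configurations}
Graphs are finite and may have loops and multiple edges. A graph may also have \emph{terminals}, which are half-edges attached to a single vertex. Terminals count toward valence but are not called edges. A vertex with a terminal attached is a \emph{terminal vertex}.

For a set $U$ of vertices of a graph $Y$, let $d(U)$ be the number of edges with exactly one end in $U$ plus the number of terminals attached to $U$. Let $Y[U]$ be the subgraph induced on $U$, with these $d(U)$ edges and terminals as its terminals. We write $Y-U$ for $Y[V(Y)\setminus U]$.

\begin{definition}
A \emph{configuration} is a nonempty connected trivalent graph $Y$ with terminals such that $d(U)\geq2$ for every nonempty $U\subseteq V(Y)$.
\end{definition}

A configuration has no loops and at least two terminals. If $Y$ is a configuration or a connected bridgeless trivalent graph, and $U$ is a nonempty proper subset of $V(Y)$ with $Y[U]$ connected, then $Y[U]$ is a configuration.

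\subsection{Labelings}
Let $K=\BF_4$ and $K^*=K\setminus\{0\}$. The additive group of $K$ is the Klein four-group. The five \emph{colors} are the elements of $K\cup\{\infty\}$.

\begin{definition}
A \emph{labeling} of a graph assigns a set of two colors to each edge and each terminal, so that every color occurs an even number of times at every vertex.
\end{definition}

A labeling of a graph without terminals is the same thing as a $5$-cycle double cover. At a trivalent vertex the three labels form a \emph{triangle} $\{a,b\},\{b,c\},\{c,a\}$. Summing over all vertices shows that every color occurs an even number of times on the terminals. Hence, if there are exactly two terminals their labels are equal, and if there are exactly three their labels form a triangle. Permuting the five colors gives the following observation.
\begin{equation}\label{eq:transitive}
\parbox{0.82\textwidth}{If a graph with two (respectively three) terminals has a labeling, then every choice of equal labels (respectively of a triangle) on its terminals extends to a labeling.}
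\end{equation}

For $x\in K^*$, put
$$L(x,1)=\{0,x\},\qquad L(x,0)=K\setminus\{0,x\}.$$
Every two-element subset $\{c,c'\}$ of $K$ equals $L(c+c',b)$, where $b\in\BF_2$ is $1$ exactly when $0\in\{c,c'\}$.

\subsection{Flows and models}
A \emph{flow} on a graph assigns an element of $K^*$ to each edge and terminal so that the values at each vertex sum to zero, with loops counted twice. Thus all flows in this paper are nowhere zero. The values of a flow on the terminals sum to zero.

\begin{definition}\label{def:model}
Let $Y$ be a configuration with terminal set $\mathcal T$.
\begin{enumerate}
\item A function $x:\mathcal T\to K^*$ is \emph{good} for $Y$ if, for every $\eps:\mathcal T\to\BF_2$ with $\sum_t\eps(t)=0$, there is a labeling of $Y$ in which each terminal $t$ has label $L(x(t),\eps(t))$.
\item A \emph{model} of $Y$ is a graph $H$, with arbitrary valences and with terminal set $\mathcal T$, such that the restriction to $\mathcal T$ of every flow on $H$ is good for $Y$.
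\item A model is \emph{colorable} if it has a flow.
\end{enumerate}
\end{definition}

Every permutation of $K$ that fixes $0$ is additive. These permutations, which include multiplication by an element of $K^*$, take flows to flows and good functions to good functions.

A single trivalent vertex is a colorable model of itself. Indeed, a flow has three distinct values $x_1,x_2,x_3$ on its terminals. The choice $\eps=(0,0,0)$ gives the triangle on $\{x_1,x_2,x_3\}$, the choice $\eps=(1,1,0)$ gives the triangle on $\{0,x_1,x_2\}$, and the other two choices are symmetric.

\section{Theorem \ref{thm:A}: Nonvanishing of the filtered $n$-color homology}\label{sec:A}

In this section we assume Theorem~\ref{thm:B}. Let $\Gamma$ be a ribbon graph of a connected graph $G$ with at least one edge. A \emph{corner} is an arc in the boundary of a vertex disk between two consecutive bands. The \emph{blowup} $G^\flat$ is the trivalent graph obtained by replacing each vertex with a circuit whose edges are the corners at that vertex. If $G$ is bridgeless, then so is $G^\flat$, since circuits of $G$ lift to circuits of $G^\flat$.

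For $\alpha\in\{0,1\}^{E(G)}$, the \emph{state graph} $\Gamma_\alpha$ is obtained by adding a half-twist to each band $e$ with $\alpha_e=1$. An \emph{$n$-face coloring} of $\Gamma_\alpha$ gives one of $n$ colors to each boundary circle so that the two sides of every band have different colors.

\begin{proposition}[{\cite[Theorem D]{BM}}]\label{prop:BM}
The dimension of $\CH^*_n(\Gamma;\BC)$ is the sum, over all $\alpha$, of the number of $n$-face colorings of $\Gamma_\alpha$.
\end{proposition}

\begin{proof}
We include a short argument. In the color basis of \cite[Section 5.3]{BM}, a generator of the chain complex is a state $\alpha$ with a color on each boundary circle. It determines, and for fixed $\alpha$ is determined by, a coloring of the corners. The part of the differential that twists a band $e$ is zero if the two sides of $e$ have different colors. Otherwise it gives a nonzero multiple of the generator of the new state with the same corner coloring. The complex therefore splits over corner colorings. Each nonzero summand is a cube of isomorphisms, whose directions are the bands with the same color at all their corners. It is acyclic if there is such a band, and otherwise it consists of a single $n$-face coloring.
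\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
In an $n$-face coloring of a state graph, the edges with a given color on one side form an even subgraph. Hence nonzero homology implies that $G$ is bridgeless.

Conversely, let $G$ be bridgeless, and choose a vertex $r$ so that all other vertices have valence two or three. Apply Theorem~\ref{thm:B} to $G^\flat$ and the circuit $P$ that replaces $r$. We get a labeling in which each edge of $P$ has a label $\{\infty,c\}$. Give the corresponding corner the color $c$. Each band at $r$ then lies between two corners that carry the two colors of its label. The labeling restricts to a labeling of $G$, so the same can be arranged at the other vertices. At a vertex of valence three, give each corner the color shared by its two bands. At a vertex of valence two, give the two corners the two colors of the common label. Now twist each band, if necessary, so that equal colors at its two ends are joined. This is a $5$-face coloring of a state graph, and Proposition~\ref{prop:BM} gives nonvanishing for all $n\geq5$.

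For Statement (1), take the colors of a face coloring with $n\leq4$ to lie in $K$. Adding the two colors along each band gives a flow, that is, a $3$-edge coloring. The Petersen graph has none.

For Statement (2), join two vertices by five edges indexed by $\mathbb Z/5$, with cyclic orders $(0,1,2,3,4)$ and $(0,2,4,1,3)$. In a face colored state graph, each boundary circle uses each edge at most once. It is therefore a cyclic sequence of two or four distinct edges whose successive differences are alternately $\pm1$ and $\pm2$. Length two is impossible modulo $5$, so all circles have length four. But their total length is ten.
\end{proof}

The example in Statement (2) is the familiar fact that a $2$-factor of the Petersen graph does not extend to a cycle double cover.

\begin{proof}[Proof of Corollary \ref{cor:general}]
We may treat the components separately and discard isolated vertices. Choose any ribbon structure, lift $P$ to a circuit of $G^\flat$, and apply Theorem~\ref{thm:B}. Restricting the five even subgraphs to $E(G)$ proves (1). Removing $E(P)$ from the member that contains it leaves an even subgraph, and every even subgraph is an edge-disjoint union of circuits. This proves (2). For (3), discard a largest member of the cover, which has at least $\frac25|E(G)|$ edges.
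\end{proof}

\section{Theorem \ref{thm:B}: Coloring around a circuit}\label{sec:B}

If the edges of a circuit have labels $\{\infty,c_i\}$, then the edges leaving it must have labels $\{c_{i-1},c_i\}$. Each piece attached to the circuit imposes one parity condition on these labels. In this section we show that all the conditions can be met at once.

\subsection{The parity lemma}

\begin{lemma}[Ulyanov {\cite[Lemma 5.1]{Ulyanov}}]\label{lem:parity}
Let $J$ be a finite set. For distinct $j,k\in J$, let $\beta_{jk}:K\times K\to\BF_2$ be $\BF_2$-bilinear, with $\beta_{jk}(x,y)=\beta_{kj}(y,x)$. Then the number of $g\in(K^*)^J$ such that
$$\sum_{k\neq j}\beta_{jk}(g_j,g_k)=0\qquad\text{for all } j\in J$$
is odd.
\end{lemma}

\begin{proof}
Modulo two, this number is
$$\sum_{g}\prod_{j\in J}\Big(1+\sum_{k\neq j}\beta_{jk}(g_j,g_k)\Big)=\sum_{S\subseteq J}\ \sum_{\varphi}\ \sum_g\ \prod_{j\in S}\beta_{j\varphi(j)}(g_j,g_{\varphi(j)}),$$
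where $\varphi$ runs over the maps $S\to J$ without fixed points. A linear function $K\to\BF_2$ sums to zero over $K^*$. If some $j\in S$ is not in $\varphi(S)$, the product is linear in $g_j$, and the sum over $g$ vanishes. Otherwise $\varphi$ is a permutation of $S$. The permutations $\varphi$ and $\varphi^{-1}$ give equal products, so only involutions remain. If $\varphi$ exchanges $j$ and $k$, the factors that involve $g_j$ multiply to $\beta_{jk}(g_j,g_k)^2=\beta_{jk}(g_j,g_k)$, which is again linear in $g_j$. Thus only $S=\emptyset$ contributes, and it contributes $3^{|J|}$.
\end{proof}

Define $q:K\to\BF_2$ by $q(x)=x^3$, so that $q(x)=1$ exactly when $x\neq0$. Let
$$\omega(x,y)=q(x+y)+q(x)+q(y)=x^2y+xy^2.$$
The form $\omega$ is $\BF_2$-bilinear, symmetric and nondegenerate, and $\omega(gx,gy)=\omega(x,y)$ for $g\in K^*$.

\begin{lemma}\label{lem:walk}
Let $\{1,\dots,\ell\}=I_0\sqcup\dots\sqcup I_m$, where $I_0$ may be empty. Let $x_1,\dots,x_\ell\in K^*$ satisfy $\sum_{i\in I_j}x_i=0$ for every $j$. Then there are $g_0,\dots,g_m\in K^*$, with $g_0=1$, that have the following property. Put $x_i'=g_jx_i$ for $i\in I_j$. For any $c_0\in K$, put $c_i=c_0+x_1'+\dots+x_i'$ and define $b_i$ by $\{c_{i-1},c_i\}=L(x_i',b_i)$. Then $c_\ell=c_0$ and
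$$\sum_{i\in I_j}b_i=0\qquad\text{for every } j.$$
Moreover, any one specified $b_i$ can be given either value by the choice of $c_0$.
\end{lemma}

\begin{proof}
For any choice of the $g_j$ we have $c_\ell=c_0$. Since $c_{i-1}\neq c_i$,
\begin{equation}\label{eq:bit}
b_i=q(c_{i-1})+q(c_i)=q(x_i')+\omega(c_0,x_i')+\sum_{h<i}\omega(x_h',x_i').
\end{equation}
This proves the last sentence. For $j\neq k$, define
$$\beta_{jk}(g,g')=\sum_{i\in I_j}\ \sum_{h\in I_k,\ h<i}\omega(gx_i,g'x_h).$$
These maps are bilinear, and
$$\beta_{jk}(g,g')+\beta_{kj}(g',g)=\omega\Big(g\sum_{i\in I_j}x_i,\ g'\sum_{h\in I_k}x_h\Big)=0.$$
Now sum \eqref{eq:bit} over $i\in I_j$. The terms containing $c_0$ sum to zero. The terms $q(x_i')$, together with the terms $\omega(x_h',x_i')$ for which $h\in I_j$, sum to $q(\sum_{i\in I_j}x_i')=0$. Hence
$$\sum_{i\in I_j}b_i=\sum_{k\neq j}\beta_{jk}(g_j,g_k).$$
By Lemma~\ref{lem:parity} we can choose the $g_j$ to make all these sums zero. Multiplying every $g_j$ by $g_0^{-1}$ does not change the sums.
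\end{proof}

\subsection{Replacing a circuit by a vertex}

\begin{proposition}\label{prop:circuit}
\mbox{}
\begin{enumerate}
\item Let $P$ be a circuit in a connected bridgeless trivalent graph $G$. If every component of $G-V(P)$ has a colorable model, then $G$ has a labeling in which every edge of $P$ has the color $\infty$.
\item Let $P$ be a circuit in a configuration $Y$. Suppose that at most one terminal of $Y$ is attached to $P$, and that all the others are attached to one component $R$ of $Y-V(P)$. Suppose that $H_R$ is a model of $R$ and that every other component has a colorable model. Form $H$ from $H_R$ by adding one vertex $p$, and attaching to $p$ the edges that joined $R$ to $P$ and the terminal on $P$, if there is one. Then $H$ is a model of $Y$.
\end{enumerate}
\end{proposition}

\begin{proof}
We prove (2) first. Fix a flow $f$ on $H$ and a function $\eps$ with sum zero on the terminals of $Y$. Let $v_1,\dots,v_\ell$ be the vertices of $P$ in order, and let $e_i$ be the edge or terminal at $v_i$ that is not in $P$. Partition the indices, and choose values $x_i$, as follows.
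\begin{itemize}
\item The class $I_0$ consists of those $i$ for which $e_i$ leads to $R$ or is a terminal. Put $x_i=f(e_i)$.
\item Each component $Q\neq R$ of $Y-V(P)$ gives a class, consisting of those $i$ for which $e_i$ leads to $Q$. These $e_i$ are all the terminals of $Q$. Let the $x_i$ be the terminal values of a flow on a model of $Q$.
\item Each chord of $P$ gives a class with two elements. Put $x_i=1$ for both.
\end{itemize}
The values in each class sum to zero; for $I_0$ this is the flow condition at $p$. Apply Lemma~\ref{lem:walk}. If some $e_i$ is a terminal, choose $c_0$ so that $b_i=\eps(e_i)$. Label the edge $v_iv_{i+1}$ of $P$ with $\{\infty,c_i\}$, where $v_{\ell+1}=v_1$, and label $e_i$ with $\{c_{i-1},c_i\}=L(x_i',b_i)$. The labels at each $v_i$ form a triangle.

A chord receives the same label from both ends, because its two values $x_i'$ agree and its two bits $b_i$ sum to zero. On the terminals of a component $Q\neq R$, the function $x'$ is a nonzero multiple of a good function and the bits sum to zero. So the labeling extends over $Q$.

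Finally, consider $R$. Since $g_0=1$, the values on its terminals are those of $f$, and they are good. The required bits are $\eps(t)$ on the terminals of $Y$ and $b_i$ on the edges to $P$. Their sum is $\sum_t\eps(t)+\sum_{i\in I_0}b_i=0$, because a terminal on $P$ contributes equally to both sums. So the labeling extends over $R$, and $f$ is good on the terminals of $Y$.

The same construction, with $R$ and $I_0$ empty, proves (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}, assuming Theorem \ref{thm:C}]
Every component of $G$ has a circuit, so we may assume that $G$ is connected. The components of $G-V(P)$ are configurations, and Proposition~\ref{prop:circuit}(1) applies. In a trivalent graph, a circuit contained in an even subgraph is a component of it.
\end{proof}

\section{Theorem \ref{thm:C}: Every configuration has a colorable model}\label{sec:C}

The first subsection collects the operations on models and flows that we need. The second finds the circuit to which Proposition~\ref{prop:circuit}(2) will be applied, and the third carries out the induction.

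\subsection{Gluing models and switching flows}

\begin{lemma}\label{lem:glue}
Let $Y$ be a configuration, and let $V(Y)=U_1\sqcup\dots\sqcup U_k$ with each $Y[U_i]$ connected. Let $H_i$ be a model of $Y[U_i]$. Then the graph $H$ obtained by joining the $H_i$ along the edges of $Y$ that run between different parts is a model of $Y$.
\end{lemma}

\begin{proof}
Let $f$ be a flow on $H$, and let $\eps$ have sum zero on the terminals of $Y$. Contracting each $U_i$ gives a connected graph. Using a spanning tree of this graph, extend $\eps$ to the edges between parts so that it has sum zero on the terminals of each $Y[U_i]$. Give each edge $e$ between parts, and each terminal $e$ of $Y$, the label $L(f(e),\eps(e))$. These labels extend over every part, since $f$ restricts to a flow on each $H_i$.
\end{proof}

\begin{lemma}[Kempe switch]\label{lem:kempe}
Let $f$ be a flow on a graph $H$, let $t$ be a terminal with $f(t)=y$, and let $y'\in K^*\setminus\{y\}$. Then there is a flow that differs from $f$ on exactly two terminals, one of which is $t$. On both terminals the values $y$ and $y'$ are interchanged.
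\end{lemma}

\begin{proof}
The linear function $K\to\BF_2$ with kernel $\{0,y+y'\}$ equals $1$ exactly at $y$ and $y'$. So at each vertex an even number of edge ends and terminals have value $y$ or $y'$. Hence there is a trail with these values from $t$ to another terminal. Add $y+y'$ along it.
\end{proof}

\begin{lemma}[cf.\ Catlin \cite{Catlin}]\label{lem:catlin}
Let $H$ be a graph with a flow. Let $t_1,t_2$ be distinct terminals, and let $S$ be a set of other terminals. Then there are a flow $f$ on $H$ and elements $z_1,z_2\in K^*$ such that
$$z_1\neq f(t_1),\qquad z_2\neq f(t_2),\qquad z_1+z_2=\sum_{t\in S}f(t).$$
\end{lemma}

\begin{proof}
Take any flow, and write $y_i=f(t_i)$ and $s=\sum_{t\in S}f(t)$. As $z_i$ ranges over $K^*\setminus\{y_i\}$, the sum $z_1+z_2$ takes all four values if $y_1\neq y_2$, and takes the values $0$ and $y_1$ if $y_1=y_2$. So we are done unless $y_1=y_2$ and $s\notin\{0,y_1\}$. In that case apply Lemma~\ref{lem:kempe} at $t_1$ with $y'=s$. If the second terminal that changes is $t_2$, then $s$ is unchanged and the new flow has $y_1=y_2=s$. Otherwise the new flow has $y_1\neq y_2$. Either way the $z_i$ exist.
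\end{proof}

\subsection{A circuit that passes near two terminals}

\begin{lemma}\label{lem:circuit}
Let $Y$ be a configuration in which each terminal vertex $u$ has exactly one terminal and two distinct neighbors. Let $N_u$ be the path formed by $u$ and these neighbors. Suppose that the paths $N_u$ are pairwise vertex-disjoint, and that
\begin{equation}\label{eq:four}
\parbox{0.8\textwidth}{at least four edges leave every vertex set that contains one of the paths $N_u$ and is disjoint from the others.}
\end{equation}
Then $Y$ has a circuit $P$ such that
\begin{enumerate}
\item $P$ contains at most one terminal vertex,
\item all terminal vertices not on $P$ lie in one component of $Y-V(P)$, and
\item $P$ meets at least two of the paths $N_u$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z$ be a minimal connected subgraph of $Y$ that contains all the paths $N_u$ and satisfies \eqref{eq:four}, with edges now counted in $Z$. We show that every circuit of $Z$ satisfies (3), and then find a circuit of $Z$ that satisfies (1) and (2).

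Let $\widehat Z$ be obtained from $Z$ by contracting each $N_u$ to a \emph{node}, also called $u$. The other vertices of $\widehat Z$ have valence at most three. A \emph{$u$-set} is a set of vertices of $\widehat Z$ that contains $u$ and no other node. It is \emph{tight} if exactly four edges leave it. By Menger's theorem, \eqref{eq:four} says that from each node there are four edge-disjoint paths to the set of other nodes. These paths cannot use a vertex of valence one, so by minimality $\widehat Z$ has no such vertex. Also, $Z$ contains all four edges of $Y$ that leave each $N_u$.

\smallskip
\noindent\emph{Claim 1. If $X$ is a tight $u$-set, then the edges of $\widehat Z$ with an end in $X$ form four paths, called legs, that start at $u$, end with the four edges leaving $X$, and share no vertex of $X$ other than $u$.}

Take four edge-disjoint paths from $u$ to the other nodes. Each uses exactly one of the edges leaving $X$. Define the legs to be their initial segments up to and including these edges. Two legs cannot share a vertex of $X\setminus\{u\}$, because such a vertex has valence at most three. Delete all edges inside $X$ and all vertices of $X$ that are not on the legs. The graph stays connected, since a path that enters $X$ can be continued along a leg to $u$. The four paths from $u$ survive. Given four edge-disjoint paths from a node $u'\neq u$ to the other nodes, stop each one when it first enters $X$, if it does, and continue it along the corresponding leg to $u$. The resulting paths are still edge-disjoint. Thus \eqref{eq:four} still holds, and by minimality nothing was deleted. This proves Claim 1.

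\smallskip
\noindent\emph{Claim 2. Every circuit of $Z$ meets at least two of the paths $N_u$.}

Otherwise $\widehat Z$ has a circuit $C$ that contains at most one node. Deleting an edge $e$ of $C$ keeps the graph connected. By minimality, $e$ therefore leaves some tight $u_e$-set $X_e$. By Claim 1, the vertices of $X_e\setminus\{u_e\}$ have valence two, so $C$ contains the entire leg that ends with $e$. In particular $C$ contains $u_e$. Hence all the $u_e$ are the same node $u$, and $u$ is the only node on $C$.

The union and the intersection of two tight $u$-sets are $u$-sets, so at least four edges leave each. By submodularity at most eight edges leave them in total, so both are tight. Hence $X=\bigcup_eX_e$ is a tight $u$-set, and every edge of $C$ has an end in $X$. By Claim 1, $X$ induces a tree, so $C$ has a vertex $v\notin X$. This vertex is not a node, and both edges of $C$ at $v$ lead to $X$. Then $X\cup\{v\}$ is a $u$-set with at most $4-2+1=3$ edges leaving it. This contradiction proves Claim 2.

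\smallskip
Let $W$ be the graph obtained from $Z$ by deleting the terminal vertices. A neighbor of a terminal vertex has valence three in $Z$ and is adjacent to only one terminal vertex. So $W$ has minimum valence at least two, and it contains a circuit. Fix a terminal vertex $r$. Choose a circuit $C$ of $W$ for which the component $R$ of $Z-V(C)$ that contains $r$ has as many vertices as possible. Let $a$ be a vertex of $C$ with a neighbor in $R$. By the choice of $C$,
\begin{equation}\label{eq:max}
\text{every circuit of $W$ that is disjoint from $R$ passes through $a$.}
\end{equation}

Let $D\neq R$ be another component of $Z-V(C)$. Suppose that $D$ contains a vertex of $W$, and let $D'$ be a component of $D\cap W$. By \eqref{eq:max}, $D'$ is a tree. Since $W$ has minimum valence at least two, at least two edges join $D'$ to $C$. Their ends on $C$ are distinct and different from $a$, because a vertex of $C$ has at most one edge outside $C$. A path through $D'$ and a subpath of $C-a$ now form a circuit that contradicts \eqref{eq:max}. Therefore $D$ contains only terminal vertices. These are pairwise nonadjacent, so $D$ is a single terminal vertex with both neighbors on $C-a$. Call such a terminal vertex \emph{isolated}.

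If there is no isolated terminal vertex, take $P=C$. Otherwise choose one, $u$, for which the subpath $Q$ of $C-a$ between its two neighbors is shortest, and let $P$ be the circuit formed by $Q$ and $N_u$. Every other isolated terminal vertex has a neighbor on $C$ outside $Q$, since otherwise its own subpath would be shorter. The vertices of $C$ outside $Q$ form a path that contains $a$, and $a$ has a neighbor in $R$. Hence all terminal vertices other than $u$ lie in one component of $Z-V(P)$.

In both cases $P$ satisfies (1) and (2) in $Z$, and therefore in $Y$. It satisfies (3) by Claim 2.
\end{proof}

\subsection{Proof of Theorem \ref{thm:C}}
Suppose the theorem is false, and let $Y$ be a counterexample with as few vertices as possible. Then $Y$ has at least two vertices, and every smaller configuration has a colorable model.

In Steps 3 and 4 we use the following observation. Suppose that $Y'$ is a smaller configuration with the same terminals, and that every labeling of $Y'$ gives a labeling of $Y$ with the same terminal labels. Then a colorable model of $Y'$ is a colorable model of $Y$, which is a contradiction.

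\medskip
\noindent\textbf{Step 1.} \emph{No edge disconnects $Y$.}

Otherwise the two sides of such an edge have colorable models. Multiply a flow on one of them by an element of $K^*$ so that it agrees on this edge with a flow on the other. Lemma~\ref{lem:glue} then gives a colorable model of $Y$.

It follows that $Y$ contains a circuit and that each vertex has at most one terminal.

\medskip
\noindent\textbf{Step 2.} \emph{$Y$ has at least four terminals.}

If $Y$ has two terminals, join them to form an edge. If it has three, attach them to a new vertex. The result is a connected trivalent graph $G$. It is bridgeless, because one side of any edge cut misses the new vertex or does not contain both ends of the new edge, and that side has the same value of $d$ as in $Y$. Let $P$ be a circuit of $Y$. It has at least two vertices, so the components of $G-V(P)$ are configurations smaller than $Y$. By Proposition~\ref{prop:circuit}(1), $G$ has a labeling, and hence so does $Y$. By \eqref{eq:transitive}, a single vertex of valence two or three is a colorable model of $Y$.

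\medskip
\noindent\textbf{Step 3.} \emph{If $|U|\geq2$, then $d(U)\geq4$.}

Suppose that $|U|\geq2$ and $d(U)\leq3$. Then $U\neq V(Y)$ by Step 2. Also, $Y[U]$ is connected, because each of its components contributes at least two to $d(U)$. So $Y[U]$ has a colorable model, and in particular a labeling.

If $d(U)=3$, let $Y'$ be obtained by contracting $U$ to a vertex. If $d(U)=2$, then two edges leave $U$ by Step 1. In this case let $Y'$ be obtained by deleting $U$ and joining these two edges into one. The graph $Y'$ is connected. Each of its vertex sets has the same value of $d$ as a vertex set of $Y$: restore $U$ if the set contains the new vertex or both ends of the new edge. So $Y'$ is a smaller configuration. By \eqref{eq:transitive}, every labeling of $Y'$ extends over $U$, a contradiction.

It follows that $d(U)\geq3$ for every nonempty $U$, and that $Y$ has no circuit of length two or three.

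\medskip
\noindent\textbf{Step 4.} \emph{If $|U|\geq3$ and exactly one terminal of $Y$ is attached to $U$, then $d(U)\geq5$.}

Suppose that $d(U)=4$. Then $U\neq V(Y)$, and $Y[U]$ is connected by Step 3. Let $H$ be a colorable model of $Y[U]$. Four elements of $K^*$ with sum zero are either all equal or form two equal pairs with different values. Accordingly, a function with sum zero on the four terminals of $Y[U]$ has \emph{type} $0$ or has type $\pi$, where $\pi$ is one of the three pairings of these terminals. The permutations of $K^*$ act transitively on the functions of each type.

The flows on $H$ have at least two different types. Indeed, a Kempe switch changes type $0$ into a pairing. A Kempe switch between the two values of a flow of type $\pi$ changes it into type $0$ or into another pairing. Hence all functions of two types are good for $Y[U]$. Define $Y'$ in one of two ways.
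\begin{itemize}
\item[(a)] If the types are $0$ and $\pi$, delete $U$ and join the four loose ends in pairs according to $\pi$. This creates one new edge and moves one terminal.
\item[(b)] If the types are two pairings, let $\{e_1,e_2\},\{e_3,e_4\}$ be the third pairing. Replace $U$ by two adjacent vertices, one incident to $e_1,e_2$ and the other incident to $e_3,e_4$.
\end{itemize}

A labeling of $Y'$ gives labels to the four terminals of $Y[U]$. They have the form $A,A,B,B$ in case (a), and they come from two triangles with a common side in case (b). So they use at most four colors. Permute the colors so that $\infty$ is not among them, and write the labels as $L(x_i,b_i)$. Each color occurs an even number of times, so $\sum x_i=0$ and $\sum b_i=0$. In case (a), $x$ has type $0$ or $\pi$. In case (b) we have $x_1\neq x_2$, so $x$ has one of the two given types. Thus $x$ is good and the labels extend over $U$. Undoing the permutation, we see that every labeling of $Y'$ gives a labeling of $Y$ with the same terminal labels.

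It remains to check that the smaller graph $Y'$ is a configuration. Three edges leave $U$, and by Step 1 each component of $Y-U$ receives at least two of them. So $Y-U$ is connected, and hence so is $Y'$. Let $X$ be a nonempty set of vertices of $Y'$, and write $d'$ for the function $d$ of $Y'$.

In case (a), $d'(X)=d(X)$ unless $X$ contains both ends of the new edge, and then $d'(X)=d(X)-2$. In the latter situation $|X|\geq2$, since a single vertex $v$ with two edges to $U$ would give $d(U\cup\{v\})\leq3$, contrary to Step 3. So $d'(X)\geq2$.

In case (b), if $X$ contains neither or both of the new vertices, then $d'(X)$ is the value of $d$ on a vertex set of $Y$. Suppose $X$ contains exactly one new vertex $v$. Then either $X=\{v\}$ and $d'(X)=3$, or $d'(X)\geq d(X\setminus\{v\})-1\geq2$. So $Y'$ is a configuration in both cases, a contradiction.

\medskip
\noindent\textbf{Step 5.} \emph{Any two terminal vertices are at distance at least three.}

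Otherwise let $U$ be the vertex set of a shortest path between two terminal vertices, so that $|U|$ is $2$ or $3$. The middle vertex, if there is one, has no terminal. By Step 3, each vertex of $U$ has exactly one edge leading out of $U$. Let $H_0$ be the disjoint union of colorable models of the components of $Y-U$. By Lemma~\ref{lem:glue}, attaching the vertices of $U$ to $H_0$ gives a model of $Y$. We show that it has a flow. Let $t_1,t_2$ be the terminals of $H_0$ that lead to the two ends of the path.

If $|U|=2$, take any flow $f$ on $H_0$. Give the edge of the path a value $z\notin\{0,f(t_1),f(t_2)\}$, and give the two terminals on $U$ the values $z+f(t_i)$.

If $|U|=3$, apply Lemma~\ref{lem:catlin} to $H_0$, with $S$ consisting of the terminal that leads to the middle vertex. Give the two edges of the path the values $z_1,z_2$, and give the two terminals on $U$ the values $z_i+f(t_i)$.

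In both cases we obtain a flow, a contradiction.

\medskip
\noindent\textbf{Step 6.} \emph{The final contradiction.}

By Steps 1, 3 and 5, the paths $N_u$ of Lemma~\ref{lem:circuit} are defined and pairwise disjoint. By Step 4, condition \eqref{eq:four} holds. Let $P$ be the circuit given by that lemma, and let $R$ be the component of $Y-V(P)$ that contains the terminal vertices not on $P$. By Step 2 there are at least three of them. So if $u$ is a terminal vertex not on $P$ and $N_u$ meets $P$, then $u$ has one neighbor on $P$ and one neighbor in $R$. Call such a vertex \emph{near}. By Statement (3) of Lemma~\ref{lem:circuit}, one of the following holds:
\begin{itemize}
\item[(i)] $P$ contains a terminal vertex $u_0$, and there is a near vertex $u_1$;
\item[(ii)] $P$ contains no terminal vertex, and there are two near vertices $u_1,u_2$.
\end{itemize}

Let $R_0$ be obtained from $R$ by deleting $u_1$ in case (i), and both $u_1$ and $u_2$ in case (ii). The deleted vertices are nonadjacent leaves of $R$, so $R_0$ is nonempty and connected. It therefore has a colorable model $H_0$. By Lemma~\ref{lem:glue}, reattaching the deleted vertices to $H_0$ gives a model $H_R$ of $R$. The other components of $Y-V(P)$ have colorable models by the minimality of $Y$. So Proposition~\ref{prop:circuit}(2) gives a model $H$ of $Y$, in which $P$ has become a vertex $p$. We show that $H$ has a flow.

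Let $t_i$ be the terminal of $H_0$ that leads to the near vertex $u_i$, and let $S$ be the set of terminals of $H_0$ that lead to $p$.

In case (i), take any flow $f$ on $H_0$ and put $s=\sum_{t\in S}f(t)$. Give the edge $u_1p$ a value $z\notin\{0,f(t_1),s\}$. Give the terminal at $u_1$ the value $z+f(t_1)$, and give the terminal at $p$ the value $z+s$.

In case (ii), take $f,z_1,z_2$ from Lemma~\ref{lem:catlin}. Give the edge $u_ip$ the value $z_i$, and give the terminal at $u_i$ the value $z_i+f(t_i)$.

In both cases all values are nonzero, and they sum to zero at $p$ and at the reattached vertices. So $H$ is a colorable model of $Y$. This contradiction proves Theorem~\ref{thm:C}, and with it Theorems~\ref{thm:B} and~\ref{thm:A}. \qed

\section{Final remarks}

Theorem~\ref{thm:A} completes the answer to the nonvanishing question for connected trivalent graphs. We always have $T(G,2)=0$. For $n=3$ and $n=4$, it is classical that the condition $T(G,n)>0$ amounts to $G$ being $3$-edge colorable (see \cite{Zhang}). For $n\geq5$, we have $T(G,n)>0$ exactly when $G$ is bridgeless.

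Our argument gives no control over which state graph supports the coloring. In particular, we do not prove that the surface can be chosen to be orientable. That is the orientable $5$-cycle double cover conjecture of Archdeacon and Jaeger, which implies Tutte's $5$-flow conjecture (see \cite{Oum}). The difficulty appears already in Definition~\ref{def:model}: orientations impose many conditions on the boundary of a configuration, while our induction depends on there being a single parity condition. Nor does the argument say anything new about $n=4$ for plane graphs, where nonvanishing is the four color theorem.

\end{document}
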